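# On the irreducibility of the Severi varieties of surfaces in $\mathbf P^3$ and of arbitrary surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth complex projective surface, $H$ a very ample divisor and $L=nH$. For $\varepsilon>0$, $n\gg0$ and $\delta\le(1-\varepsilon)\dim|L|$, we prove that the Severi variety of $\delta$-nodal curves in $|L|$ has exactly one principal component. The curves of any other component lift to a cover of $S$. In particular, on every smooth surface in $\mathbf P^3$ the Severi variety is irreducible for $\delta\le\frac23\dim|L|-O(n)$.

## Introduction

Harris proved in [H] that irreducible plane curves of given degree with $\delta$ nodes form an irreducible family, as Severi had asserted.

The same families exist on any smooth projective surface $S$. Let $H$ be very ample and $L=nH$. The *Severi variety* $V_\delta$ is the closure in $|L|$ of the locus of irreducible curves with $\delta$ nodes and no other singularity. A component is *regular* if the nodes of its general curve impose independent conditions on $|L|$. It then has the expected dimension $\dim|L|-\delta$, where $\dim|L|=L^2/2+O(n)$.

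For surfaces in $\mathbf P^3$, Chiantini and Sernesi [CS] proved that all components are regular if $\delta<L^2/4-O(n)$. Chiantini and Ciliberto [CC] constructed regular components on a general surface for all $\delta\le\dim|L|$, when $n\geq\deg S$ (see also [Ch]). They also found components of excessive dimension, with genus linear in $n$, and asked whether the regular component is unique.

Much less is known about irreducibility. On an arbitrary surface, Ballico [B] proves it for a number of nodes linear in $n$. Keilen [K] gives numerical criteria under hypotheses on the Néron–Severi group. For primitive classes on general K3 surfaces see [CD] and [BL]. Covers of $S$ are a known source of extra components: Dedieu [D] observed this for rational self-maps of K3 surfaces, and it occurs on Enriques surfaces [CDGK]. Zahariuc [Z] classified the components by isogenies for primitive classes on general abelian surfaces.

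We prove that, on every surface, covers are the only source of extra components once the geometric genus is a positive fraction of the arithmetic genus. Call a component *$b$-regular* if the nodes of its general curve impose independent conditions on $|L-bH|$. Our main result (theorem 5.1, with proposition 1.3) is the following.

*Given $S$, $H$ and $\varepsilon>0$, there are constants $b,c$ such that, for $n\gg0$ and $\delta\le(1-\varepsilon)L^2/2$:*

*(i) $V_\delta$ has exactly one $b$-regular component, and its monodromy on the nodes is the full symmetric group;*

*(ii) the general curve of any other component lifts to a generically finite cover $T\to S$, of degree $k$ with $2\le k\le c$, and has intersection number at most $c$ with the ramification divisor. In this case $\delta\ge(1-\frac1k)L^2/2-cn$.*

Hence $V_\delta$ is irreducible for $\delta\le L^2/4-O(n)$ on every surface, and the coefficient $1/4$ is optimal. On every smooth surface in $\mathbf P^3$ it is irreducible for $\delta\le L^2/3-O(n)$ (corollary 5.6). The question of [CC] is thus answered affirmatively, for large $n$, in two thirds of the range, and up to covers in all but an arbitrarily small fraction of it. We do not decide whether the covers in (ii) occur on a general surface in $\mathbf P^3$, and we do not treat genus $o(n^2)$.

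As in [H], the proof uses degeneration and monodromy. Two difficulties are new: one cannot degenerate to rational curves, and limit curves may have multiple, obstructed components. After treating covers in §1 and local questions in §2, we show in §3 that if a limit curve is singular at many general points, many of these singularities survive on nearby integral curves. In §4 we deduce degeneration and monodromy theorems. In §5 we gather the nodes into points of high multiplicity, until we reach a linear system.

## 0. Notation

We work over $\mathbf C$. $K$ is the canonical class and $\deg C=C\cdot H$. Elements of $R_j=H^0(S,jH)$ are called *forms* of degree $j$.

For a reduced curve $C$, $\tilde C$ is the normalization and $\mathcal A_C\subset\mathcal O_S$ is the adjoint ideal, of colength $\delta(C)$. For any curve, $g(C)$ is the sum of the geometric genera of its distinct components. A reduced $C\in|L|$ is *$b$-regular* if $R_{n-b}$ surjects onto $\mathcal O_S/\mathcal A_C$.

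The nodes of a curve in a regular component $V$ can be smoothed independently. A component obtained by retaining a subset of them is a *smoothing* of $V$.

An integral curve $X$ is *$\tau$-large* if $\deg X\le\deg L$ and $g(X)\ge\tau n^2$. It is *large* if this holds for some constant $\tau>0$.

We argue along a sequence $n\to\infty$. All objects depend on $n$, and all assertions, including $O$ and $o$, are meant along a fixed non-principal ultrafilter. Constants do not depend on $n$. An assertion valid for every sequence of choices holds uniformly, as one sees by making the worst choice for each $n$.

We use the following standard facts.

**(0.1)** For $1\le b\le n/2$, duality shows that $C$ is $b$-regular if and only if $H^0(S,K+bH)\to H^0(\tilde C,K+bH)$ is onto.

**(0.2)** A family of integral curves on a smooth surface $T$, with general member $C$, has dimension at most $h^0(\tilde C,\omega_{\tilde C}-K_T)$ [AC]. So a family of curves on $S$ has dimension at most $g(C)+O(\deg C)$.

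**(0.3)** Beyond a degree depending only on $(S,H)$, the Hilbert function of a finite subscheme of $S$ increases strictly until it reaches the length.

**(0.4)** Given $s$ very general points, a curve of degree $m$ contains $O(m^2)$ of them, and its multiplicities at them have sum $O(m\sqrt s)$.

**(0.5)** Let $Y$ be an irreducible analytic germ, finite over a vector space, and $\varphi$ a holomorphic map on $Y$. At each of its points, the tangent cone to the image of a fibre of $\varphi$ contains a limit of spaces $\ker d\varphi$, taken at general points of $Y$.

For one function and a general point of the fibre, (0.5) is Thom's condition [Hi]. One reduces to this case by cutting with general combinations of the components of $\varphi$, and passes to tangent cones by deforming to the cone.

## 1. Components Arising from Covers

The first lemma is a form of the Castelnuovo–Halphen argument.

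**Lemma 1.1.** *Let $X$ be $\tau$-large and $\beta\ge1$. With constants depending only on $S,H,\tau$:*

*(a) a line bundle $M$ on $\tilde X$ of degree at most $\beta n$ has $h^0(M)=O(\beta^2)$;*

*(b) a rational function $v$ on $X$ of degree at most $\beta n$ is a root of a nonzero polynomial of degree $O(1)$, whose coefficients are forms of one degree $O(\beta)$.*

*Proof.* Let $\Gamma$ be a general hyperplane section. It has $d$ points, with $d$ comparable to $n$. Suppose $H^0(M)\to H^0(M|_\Gamma)$ has rank $r\ge2$. By uniform position [ACGH], any $r$ points of $\Gamma$ impose independent conditions. Hence $\Gamma$ imposes independent conditions on $jM+iH$ for $j=\lceil d/(r-1)\rceil$ and all $i\ge0$. It follows that $H^1(jM)$ injects into $H^1(jM+iH)$ for all $i$, so it vanishes. Thus $j\beta n\ge g(X)-1$ and $r=O(\beta)$. Summing this estimate over the bundles $M-iH$ gives (a).

For (b), take $m=\lceil k\beta\rceil$. The space $\bigoplus_{i\le k}R_mv^i$ has dimension of order $km^2$, and it maps to a space of dimension $O(m^2)$ by (a). Take $k$ a large constant. $\square$

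A root becomes integral after multiplication by the leading coefficient. So the factors over $\mathbf C(S)$ of such a polynomial can also be written with coefficients of degree $O(\beta)$.

The *essential points* of a singularity at $x$ are $x$ and the infinitely near points blown up in its minimal embedded resolution. Let $m_p$ be their multiplicities and $k=m_x$. Put
$$\eta=\sum_{p\ne x}(m_p-f_p),$$
where $f_p=1$ for free points and $f_p=0$ for satellite points. Every free essential point of multiplicity one is followed by a satellite one. Hence $k-2+\eta\ge\frac14\sum m_p$, unless the singularity is a node.

**Lemma 1.2.** *Let $X$ be a reduced curve with $\tau$-large components, moving in an equisingular family of dimension at least $g(X)-\sigma$. If $\sigma/n^2$ is small in terms of $\tau$, then $\sum m_p=O(\sigma+n)$, the sum being over the essential points of the non-nodal singularities.*

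*Proof.* Let $\kappa$ be a small constant. Select essential points in order, one singularity after another, until they are exhausted or their multiplicities have sum $D\ge\kappa n^2$. Fixing them imposes at most $\frac34D+O(n)$ conditions: two for a point of $S$ and one for a free point. Apply (0.2) on the blow-up, together with Riemann–Roch and lemma 1.1. We get
$$g(X)-\sigma-\tfrac34D\le g(X)-D+O(n)+O(D^2/n^2).$$
For small $\kappa$ this gives $D=O(\sigma+n)$. In particular the points were exhausted. $\square$

**Proposition 1.3.** *Let $V$ be a component of $V_\delta$ whose general curve $C$ is large and is not $\beta_0$-regular, where $1\le\beta_0=o(n)$. Then:*

*(a) $C$ is not $b'$-regular for some constant $b'$;*

*(b) $C$ lifts to a smooth surface $T\to S$ of degree $k\ge2$, birational to a hypersurface of bounded degree in $S\times\mathbf P^1$. Moreover $\delta\ge(1-\frac1k)L^2/2-O(n)$, and $(K_T-K)\cdot C=O(1)$ for any such smooth model.*

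*Proof.* Choose $\beta_1=o(n)$ with $\beta_0=o(\beta_1)$. Call a function on $C$ *old* if it is the restriction of a rational function on $S$ with polar divisor of degree at most $\beta_1$.

Suppose all functions of degree $O(\beta_0n)$ are old. A section of $K+\beta_0H$ on $\tilde C$ then comes from a meromorphic section on $S$, with zeros $Z$ and poles $\Gamma$, where $\deg\Gamma=o(n)$. Each branch $\gamma$ of $C$ at a point $x$ is smooth and satisfies $\gamma\cdot\Gamma\le\gamma\cdot Z$. Hence $\gamma\cdot\Gamma\le(Z\cdot\Gamma)_x$. By the index theorem,
$$n\deg\Gamma=C\cdot\Gamma\le2(K+\beta_0H+\Gamma)\cdot\Gamma\le o(n)\deg\Gamma .$$
So $\Gamma=0$, which contradicts (0.1).

Let then $v$ be a function of least degree which is not old, and put $\beta=\max(1,\deg v/n)=o(n)$. By lemma 1.1 the graph of $v$ lies on an integral hypersurface of $S\times\mathbf P^1$ depending on $O(\beta^2)$ parameters. Its degree $k$ over $S$ is bounded, and $k\ge2$ because $v$ is not old. Let $T$ be a smooth model.

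A subfamily of $V$ of dimension at least $g(C)-O(n+\beta^2)$ lifts to $T$. On $T$ the curve $C$ is nef. By (0.2) and Clifford's theorem $K_T\cdot C=O(n+\beta^2)$, so $C^2\ge2g(C)-o(n^2)$.

By Reider's theorem [R], $|K_T+5H|$ separates general points. So some ratio $v'$ of its sections is not in $\mathbf C(S)$. If $v'|_C$ were old, equal to $r|_C$, the nonzero function $v'-r$ would vanish on $C$. Intersecting its polar divisor with $C$ would give $C^2=o(n^2)$. Thus $v'|_C$ is not old, and minimality gives $\beta n=O(n+\beta^2)$. Therefore $\beta=O(1)$.

Multiplying $v$ by its leading coefficient and by a section of $K+jH$, for a constant $j$, gives (a) by (0.1). The index theorem on $T$ gives $C^2\le L^2/k$, whence the bound on $\delta$. Finally $h^0(\tilde C,K_T)=O(1)$ by lemma 1.1, so (0.2) reads
$$g(C)-K\cdot C-O(1)\le g(C)-K_T\cdot C+O(1).\qquad\square$$

**Example 1.4** (compare [CDGK], [Z]). Let $T\to S$ be a connected étale double cover and let $n$ be even and large. A general curve of $|\frac n2H|$ on $T$ maps to a curve in $|L|$ with $L^2/4$ nodes. The lifting is preserved by deformation, and it prevents $b$-regularity for large constant $b$, by (0.1). So $V_{L^2/4}$ is reducible, by theorem 5.1.

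## 2. Nodal Deformations of Singular Curves

We begin with a dimension estimate, proved by a pseudoconcavity argument.

Let an irreducible germ $(Y,y)$ parametrize curves in finitely many bidiscs, indexed by $a\in I$. In each bidisc, with coordinates $(z,w)$, the curves are given by a Weierstrass polynomial in $w$ of degree $k_a$. The curve at $y$ may be non-reduced. Off a hypersurface $h=0$, assume that the curves are reduced and that the branch values of $z$ on their normalizations are locally distinct holomorphic functions.

For $h(u)\neq0$, let $r_a(u)$ be the least $r$ such that the part of the normalization over $|z|\le r$ has the property chosen from these two:

(i) one connected component contains the four preimages of two marked nodes $p_a,q_a$;

(ii) its first homology is nonzero.

We truncate $r_a$ at a fixed small radius. Put $r=\max r_a$, and let $Z\subset Y$ be the set where $\liminf r=0$.

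**Lemma 2.1.** *Put $c=\sum(k_a+1)$ in case (i) and $c=\sum k_a$ in case (ii). If $y\in Z$, the germ $(Z,y)$ lies in no analytic subset of codimension greater than $c$.*

*Proof.* The function $r$ is lower semicontinuous off $h=0$. The connecting paths, or the cycle, can be drawn over the open disc $|z|<r_a(u)$ and away from the branch values, with the following exceptions. The paths end at the marked nodes and pass through at most $k_a-1$ ramification points; the cycle passes through at most $k_a$. Thus $r$ does not increase near $u$ if we keep $c$ suitable holomorphic functions constant.

If the lemma fails, there is a map $\pi:Y\to\mathbf C^{\dim Y-c-1}$ with $Z\cap\pi^{-1}(0)=\{y\}$. On a small sphere around $y$, in the fibres near $\pi^{-1}(0)$, we then have $r\ge r_0>0$. Choose such a fibre containing a point with $r<r_0/2$. On its intersection with the closed ball, minimize
$$\log\max(r,r_0/2)-\epsilon(\|u\|^2+\log|h|).$$
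For small $\epsilon>0$ the minimum is attained at an interior point with $h\ne0$. Through it passes a curve in the fibre along which $r$ does not increase. On this curve $\|u\|^2+\log|h|$ has a local maximum, which is impossible. $\square$

Let $(X,x)$ be a reduced plane curve singularity. Let $D$ be the space of small perturbations of its equation by a sufficiently large finite-dimensional space of functions. It is the base of a versal deformation. A *sheet* with $j$ nodes is a local irreducible component of the closure of the $j$-nodal locus in $D$. The connected components of the normalization of its general curve divide $X$ into *pieces*.

We recall from [T], [DH], [KP] the following facts. The $\delta$-constant stratum $\Delta$ is the only sheet with $\delta(X)$ nodes, and the discriminant is the only sheet with one node. The equisingular stratum has codimension
$$\operatorname{cod}(X)=\delta(X)+k-2+\eta ,$$
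and its tangent space is given by an ideal contained in the adjoint ideal. For several singular points we add these numbers.

**Proposition 2.2.** *(a) Every sheet contains $\Delta$.*

*(b) The monodromy group of a sheet contains the transposition of any two nodes whose four preimages lie on one connected component of the normalization.*

*Proof.* Let the sheet have $j$ nodes, and let $Y$ be its normalization in a cover ordering them. For $u\in Y$, consider a piece $X'$ of a singular point of the curve $X_u$. Let it have multiplicity $k$ and $\varrho$ branches, and let it absorb $\delta(X')-e$ nodes. Connectedness gives $e\ge\varrho-1$, and
$$\operatorname{cod}(X_u)-j\ge e+k-2+\eta(X').\tag{2.1}$$
We apply lemma 2.1 to the deformations of $X'$ over $(Y,u)\times\mathbf C$, where the second factor translates $z$. At a point of $Z$, the translation is the coordinate of a singular point.

(a) Suppose $j<\delta(X)$. In any neighbourhood of the origin choose $u$ with $\delta(X_u)>j$ and $\operatorname{cod}(X_u)$ minimal. Choose a piece with $e\ge1$. Case (ii) of the lemma and minimality give $\operatorname{cod}(X_u)-j\le k-1$. By (2.1), $e=1$ and $\eta=0$, so $k=\varrho=2$. Thus $X_u$ is nodal with $j+1$ nodes. The sheet therefore contains a sheet with $j+1$ nodes, and we conclude by induction.

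(b) Among the points $u$ where the two nodes are absorbed by one piece $X'$, choose one with $\operatorname{cod}(X_u)$ minimal. Case (i) gives $\operatorname{cod}(X_u)-j\le k$, so $e+\eta\le2$. We also have $e\ge\varrho-1$ and $\delta(X')-e\ge2$.

If $\eta=0$ the singularity is ordinary, and these conditions are incompatible. If $\eta=1$ and $\varrho\le2$, it is $A_2$, $A_3$ or $D_5$, and only $D_5$ with $e=1$ remains. If $\eta=2$, then $e=0$ and $\varrho=1$, which gives $A_4$ or $E_6$. The deformations are as follows.

- $A_4$: $w^2=(z-\alpha)(z^2+\beta z+\gamma)^2$.
- $E_6$: $\zeta\mapsto(\zeta^3+\alpha\zeta,\ \zeta^4+\beta\zeta^2+\gamma\zeta)$. The nodes correspond to the roots of $s^3+(2\alpha-\beta)s-\gamma$.
- $D_5$: $zw^2+2aw+f(z)=0$, with $f$ a monic quartic and $zf-a^2=(z-\alpha)(z^2+\beta z+\gamma)^2$.

In each case small loops around the tacnodal locus give all transpositions. We may put the other pieces in general position, so that these loops fix all other nodes. $\square$

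From now on we fix $b\to\infty$ with $b=o(n)$, and a general curve $\Theta\in|bH|$.

**Lemma 2.3.** *There is a dense open subset of the linear series cut by $|L|$ on $\Theta$ such that every $C\in|L|$ cutting a divisor in it is integral and $b$-regular.*

*Proof.* Take an irreducible family dominating the series. Its general member $C$ is reduced, and its tangent space lies in $H^0(\mathcal A_C(L))$. Hence
$$R_n=H^0(\mathcal A_C(L))+\Theta R_{n-b}.$$
By (0.3), $C$ is $b$-regular. The adjoint conditions are then independent on $|K+L|$ as well, so $\tilde C$ is connected. $\square$

We call these curves *good*, and we call the $b$-regular components *principal*. The same tangent space computation shows that a component is principal if and only if it contains good curves.

**Proposition 2.4.** *Let $C$ be good. Choose a sheet at each singular point, with $j$ nodes in all. Their preimage in $|L|$ is one local irreducible component of $V_j$, and its monodromy group contains the local ones.*

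*In particular $C$ lies on a unique component $V(C)$ of $V_{\delta(C)}$, and every component of a Severi variety through $C$ is a smoothing of $V(C)$.*

*Proof.* Let $Y_x\to D_x$ be the normalized covers ordering the nodes. The fibre product of $|L|$ and $\prod Y_x$ over $\prod D_x$ is cut out of an irreducible germ by $\sum\dim D_x$ equations. Its components have dimension at least $d=\dim|L|-j$. By Grothendieck's theorem [G, XIII 2.1], it cannot be disconnected by removing a subset of dimension at most $d-2$.

Let $C'$ be near $C$. By (0.3), any scheme obtained by increasing the length of the adjoint scheme of $C'$ by at most $2$ imposes independent conditions on $|L|$. Hence the curves with $\operatorname{cod}(C')\ge j+i$ have dimension at most $d-i$, for $i=0,1,2$. Moreover $|L|$ is versal at those with $\operatorname{cod}(C')\le j+1$, so the fibre product is normal there. It is therefore irreducible. The last assertion follows from proposition 2.2(a). $\square$

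## 3. Limits of Adjoint Systems

A limit of adjoint systems may be smaller than the adjoint system of the limit. The next lemma controls the extra conditions.

Let $\mathcal C$ be a proper flat family of connected curves over a disc with coordinate $t$. Assume the general fibre is smooth and the special fibre $C_0$ is reduced. Let $f:\mathcal C\to S$ have degree at most $\deg L$ on the fibres. Let $X=\bigcup X_i$ be a nonempty union of components of $C_0$ mapping birationally onto $\tau$-large curves. Assume $C_0$ is nodal along its other components.

The intersection form on those other components is negative definite. So, after a base change, they support an effective Weil divisor $E$ such that $f^*H+E$ has degree zero on each of them. Put $\mathcal M_j=\mathcal O(j(f^*H+E))$.

**Lemma 3.1.** *Let $b_0\to\infty$, $b_0=o(n)$. If $\alpha\in H^1(C_0,\mathcal M_{b_0})$ is the restriction of a torsion element of $H^1(\mathcal C,\mathcal M_{b_0})$, then $\alpha$ is killed by a nonzero form of degree $O(b_0)$.*

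*Proof.* On a component outside $X$, the sheaf $\mathcal M_j$ modulo torsion has degree at most zero. The degree is negative unless $\mathcal M_j$ is invertible where that component meets the others. Hence a section on $C_0$ vanishing on $X$ is zero. Lemma 1.1 gives
$$h^0(C_0,\mathcal M_j)\le c_0j^2,\tag{3.1}$$
with $c_0$ independent of $j$. All degrees below are $O(b_0)$, so multiplication by a nonzero form is injective on sections.

*Step 1. For a subspace $A\subset H^0(C_0,\mathcal M_j)$ and a constant $l$, one has $\dim(A^lR_{2l})\ge l^2\dim A$.*

Filtering $A$ by vanishing on the $X_i$, we reduce to one component. Consider the field of sequences of functions of degree $O(b_0n)$ on $X_i$. By lemma 1.1(b) it is algebraic of bounded degree, hence finite, over the field of sequences of quotients of forms of degree $O(b_0)$. Choose a primitive element. At a general point of $S$, take local coordinates $z,w$ which are ratios of linear forms, and a root in $\mathbf C[[z,w]]$ of the minimal polynomial.

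This embeds the finitely many spaces under consideration in $\operatorname{Frac}\mathbf C[[z,w]]$, linearly and compatibly with products. We count leading exponents, as for Okounkov bodies [LM]. The space $A$ has $\dim A$ of them. The elements $a^lz^iw^{i'}$ with $0\le i,i'<l$ have $l^2\dim A$ of them.

*Step 2.* For $m\ge1$, let $A^m_j\subset H^0(C_0,\mathcal M_j)$ consist of the sections which extend modulo $t^m$. Let $B^m_j\subset H^1(C_0,\mathcal M_j)$ be the image of the classes killed by $t^m$, with $B^0_j=0$. The coboundary divided by $t^m$ gives isomorphisms
$$\partial:A^m_j/A^{m+1}_j\to B^m_j/B^{m-1}_j .$$
On the graded ring $\bigoplus_jA^m_j$, the map $\partial$ is a derivation which kills all forms.

By lemma 1.1(b), each $s\in A^m_j$ satisfies a squarefree equation $P(s)=0$ whose coefficients are forms. Then $P'(s)\partial s=0$, so $\partial s$ is killed by the resultant of $P$ and $P'$, a nonzero form of degree $O(j)$.

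One form of degree $O(j)$ works for all $s$. Indeed, let $e_i$ be a basis of $\partial A^m_j$. The generic element $\sum\lambda_ie_i$ is killed by a nonzero form $\phi(\lambda)$, polynomial in $\lambda$. Differentiating in $\lambda_i$ gives $\phi^2e_i=0$, and we specialize $\lambda$. By the Leibniz rule, $\phi^2(A^m_j)^lR_{2l}$ consists of sections which extend modulo $t^{m+1}$.

*Step 3.* Suppose the lemma is false. We construct degrees $b_0<b_1<\cdots$. Given $b_i$, let $m_i\ge1$ be the least $m$ such that the product of $\alpha$ with some nonzero form lies in $B^m_{b_i}$. Put $a_i=\dim A^{m_i}_{b_i}$. Take $\phi$ from step 2 for this space, and put $b_{i+1}=l(b_i+2)+2\deg\phi$.

Then $m_{i+1}\le m_i$. By minimality, $R_{b_{i+1}-b_i}$ injects into $B^{m_i}_{b_{i+1}}/B^{m_{i+1}-1}_{b_{i+1}}$. This quotient has dimension $a_{i+1}-\dim A^{m_i+1}_{b_{i+1}}$. Steps 1 and 2 give
$$a_{i+1}\ge l^2a_i+\dim R_{b_{i+1}-b_i}.$$
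For a large constant $l$ we get $a_{i+1}/b_{i+1}^2\ge a_i/b_i^2+\frac14$. After boundedly many steps this contradicts (3.1). $\square$

We shall have to preserve singularities obtained earlier. A *base condition* $\mathfrak b$ consists of very general points $P_c$ with integers $M_c\ge2$, and very general points $Q_1,\dots,Q_\nu$. It is *small* if $\nu+\sum M_c=o(n^2)$.

A *marked component* $U$ is the normalization of a principal component in an irreducible cover which selects $\nu$ ordered nodes. We write $\delta(U)$ for its number of nodes. Let $U(\mathfrak b)\subset U$ be the locus where the curve has multiplicity at least $M_c$ at each $P_c$ and the marked nodes lie at the $Q_i$.

For small $\mathfrak b$, a pair $(U,W)$ is *admissible* if $W$ is an irreducible component of $U(\mathfrak b)$ which contains a good curve where the sheets of $U$ at all the $P_c$ are the $\delta$-constant ones. For the rest of this section we pass to affine cones, and write $F\in R_n$ for the equation of a curve.

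**Lemma 3.2.** *If $(U,W)$ is admissible, $W$ has codimension $o(n^2)$ in $U$. Moreover there is $b_0=o(n)$, $b_0\ge b$, with the following property. At a general point of $W$, the tangent space to the fibre of $F\mapsto F|_\Theta$ on $W$ contains a limit of spaces*
$$\vartheta\cdot H^0(\mathcal A_{C'}(L-b_0H)),\tag{3.2}$$
*where $0\ne\vartheta\in R_{b_0}$ and $C'$ is a general curve of $U$ tending to that point.*

*Proof.* Near a general point of $W$, the germs at $P_c$ of the curves of $U$ have a simultaneous normalization by discs [T]. Take general coordinates $(z,w)$ at $P_c$. On each disc choose a parameter in which $z$ is a monic polynomial without subleading term. Let $\varphi$ consist of these polynomials, the remainders of $w$ modulo them, the positions of the marked nodes, and $F|_\Theta$.

The fibre of $\varphi$ through our point lies in $W$. By (0.4), $\varphi$ has $o(n^2)$ components, which proves the first claim.

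At a general $C'$, the zeros of $z$ and $dz$ on the discs are simple, because small jets of $C'$ vary freely by (0.3). The differential $d\varphi$ kills every adjoint divisible by $\Theta$ whose normal field vanishes at these zeros and at the marked nodes. These $o(n^2)$ points lie on a form of degree $o(n)$. Let $\vartheta$ be its product with $\Theta$, and apply (0.5). $\square$

**Proposition 3.3.** *Let $(U,W)$ be admissible and $y\in W$. Let $x_a$, $a\in I$, be points satisfying (0.4), with $|I|\sim\gamma n^2$ for a constant $\gamma>0$. Suppose each component of the curve $C_y$ through one of them is $\tau$-large and has multiplicity one. Consider two cases.*

*(A) The $x_a$ are singular points with Milnor number at most $\mu$, and $t_a$ is the map to the base of the miniversal deformation.*

*(B) The sheets of $U$ at the $x_a$ have no nodes, $C_y$ has multiplicity greater than $M$ there, and $t_a$ is the $(M-1)$-jet of $F$ at $x_a$.*

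*Suppose $\gamma$ is small in terms of $\tau$, and also of $\mu$ in case (A). Then there are good points of $W$, arbitrarily near $y$, at which at least half of the $t_a$ vanish.*

*Proof.* Let $X$ be the union of the components through the $x_a$. Put $m=\lceil c_1\gamma n\rceil$, where $c_1$ depends only on $\tau,\mu$ and is determined below. Call a section of $mH$ on $\tilde X$ *continuous at $a$* if, within each piece at $x_a$, it has the same value on all branches. By lemma 1.1 the sections form a space of dimension $O(\gamma^2n^2)\le|I|/4$. Choose $I_0\subset I$ with $|I_0|\le|I|/4$ such that continuity on $I_0$ implies continuity on $I$.

As in sparse approximation, we minimize a sum of norms. Take general points of $W$ tending to $y$. On the fibre of $F\mapsto F|_\Theta$ through each of them, within a small closed ball, minimize
$$\sum_{a\notin I_0}\|t_a\|+\|F-F_y\|^2 .$$
The minimizers are good and tend to $y$. Suppose the conclusion fails. Passing to a subsequence, the set $J$ of indices $a\notin I_0$ with $t_a\ne0$ is fixed and has more than $|I|/4$ elements. We may also assume $t_a/\|t_a\|\to v_a$ for $a\in J$.

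By (0.5) and lemma 3.2, the tangent cone to the fibre at a minimizer contains a limit of spaces (3.2). Write the first order condition for a minimum on this linear space, using Hahn–Banach for the terms with $t_a=0$, and pass to the limit. We obtain a functional
$$\xi=\sum_{a\notin I_0}\xi_a,\qquad \xi_a=u_a\circ dt_a,\qquad u_a(v_a)=1\ \text{ for }a\in J,$$
which vanishes on a limit at $y$ of spaces (3.2). By curve selection this limit is taken along a holomorphic arc $(C_t,\vartheta_t)$. Here $C_t$ is nodal for $t\ne0$, and $t_a(C_t)$ has leading direction $v_a$ for $a\in J$.

Take the stable reduction of the maps $\tilde C_t\to S$ and contract the curves over the $x_a$. Call the result $\mathcal C$. Near $x_a$ it is the normalization of the surface swept by the $C_t$, and its points over $x_a$ correspond to the pieces. The trace identifies $\omega_{\mathcal C}$ there with the ideal of the curve of nodes.

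For $a\in J$, $\xi_a$ does not vanish on the restriction of this ideal to $t=0$. In case (B) the ideal is the unit ideal. In case (A), differentiate the miniversal equation along the arc and divide by the largest possible power of $t$. The result vanishes at the nodes and represents a nonzero multiple of $v_a$.

By local duality, the functionals $\xi_a(\vartheta_0\,\cdot)$ are principal parts for $K+b_0H$ at the points of $C_0$ over the $x_a$. Their sum is a class in $H^1(C_0,K+b_0H)$. It is orthogonal to all sections of $\omega_{C_0}(-K-b_0H)$ which extend to $\mathcal C$, since these are limits of adjoints. By duality over the disc, it is the restriction of a torsion class.

Multiply it by a section of $jH-K$, for a constant $j$, and apply lemma 3.1. We obtain a meromorphic section $s$ of some $\mathcal M_{b_1}$ on $C_0$, with $b_1=o(n)$. Its principal parts are the given ones, multiplied by a section which vanishes at $o(n^2)$ of the $x_a$. Thus $s$ is regular over $I_0$, and it fails to be regular over all but $o(n^2)$ points of $J$.

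On $\tilde X$, the poles of $s$ over each $x_a$ have bounded degree. Indeed, in case (A) $\xi_a$ kills $\mathfrak m_{x_a}^\mu$, and in case (B) it kills $\mathfrak m_{x_a}^M$, which contains the adjoint ideal. For a general linear form $\ell$, the function $v=s/\ell^{b_1}$ therefore has degree $O(\gamma n^2)$.

By lemma 1.1, $v$ satisfies a squarefree equation with coefficients of degree $O(\gamma n)$. If $c_1$ is large, there is a nonzero form $\psi$ of degree $m$ divisible by the leading coefficient and the discriminant. Then $\psi v$ is a regular section of $mH$ on $\tilde X$. It is continuous on $I_0$, hence on $I$.

Where $\psi(x_a)\neq0$, the roots of the equation are holomorphic near $x_a$ and have distinct values. So $v$ agrees with a single root on each piece, and $s$ is regular over $x_a$. By (0.4) we get $|J|=O(\gamma^2n^2)$, a contradiction for small $\gamma$. $\square$

The good curves so obtained are $\tau$-large, by semicontinuity of the genus.

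## 4. Degeneration and Monodromy

**Lemma 4.1.** *Let $x_1,\dots,x_s$ be very general, with $s\ge\theta n^2$. There is $\tau>0$, depending on $\theta$, such that for every $C\in|L|$ at least half of the points satisfy the following: $C$ has multiplicity $O(n/\sqrt s)$ at the point, and all components through it are $\tau$-large. These properties persist for nearby curves at nearby points.*

*Proof.* The multiplicity bound holds at three quarters of the points by (0.4). A component $A$ which is not $\tau$-large has $g(A)\le\min(\tau n^2,O((\deg A)^2))$, so $g(A)=O(\sqrt\tau\,n\deg A)$. By (0.2), the union of these components contains $O(\sqrt\tau\,n^2)$ of the points. The last assertion is semicontinuity. $\square$

Let $(U,W)$ be admissible with $\dim W\ge\varepsilon n^2/4$, and let $g_W$ be the genus of the general curve of $W$. By lemma 3.2 and (0.2), $g_W=\dim W+o(n^2)$.

Fix an integer $r$ and put $s=\lfloor\varepsilon n^2/5r\rfloor$. Take $s$ new very general points $x_a$. Through each take $r$ algebraic arcs $x_{a,i}(t)$ with very general velocities. For $I\subset\{1,\dots,s\}$, blow up the points $(x_a,0)$, $a\in I$, in the constant family with fibre $S$. The special fibre acquires a plane over each of these points.

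Consider the curves of $W$ through all the $x_{a,i}(t)$ with $a\in I$, for general $t$. Let $\Omega(W,I)$ be the space of their limits at $t=0$, taken both in $W$ and as cycles on the special fibre. It has pure dimension $\dim W-r|I|$.

Take a limit for the full index set, and choose $I$ among the points given by lemma 4.1, with $|I|=\lfloor\lambda s\rfloor$ for a small constant $\lambda$. Then $\Omega(W,I)$ has a component whose general curve has multiplicity $O(\sqrt r)$ at each $x_a$, $a\in I$. Put
$$\sigma=\sqrt r\,|I|.$$

**Lemma 4.2.** *Let $y$ be general in a component of $\Omega(W,I)$ satisfying this multiplicity bound. Let $C_y\in|L|$ be its curve, and let $C_0$ be the domain of a stable limit of normalizations lying over $y$. With constants independent of $r$ and $\lambda$:*

*(a) the plane over $x_a$ contains a part $G_a$ of the limit, of degree at most $\operatorname{mult}_{x_a}C_y$, passing through $r$ general points;*

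*(b) $C_y$ moves in a family of dimension at least $g(C_y)-O(\sigma)$, and $g(C_y)\ge g_W-O(r|I|)$;*

*(c) $C_0$ has $O(\sigma)$ nodes. Call a component of $C_0$ hidden if it does not map birationally onto a multiplicity one component of the limit cycle. The hidden components have total genus $O(\sigma)$.*

*Proof.* The curve $G_a$ is defined by the initial form of the equation in $(z,w,t)$, which gives (a). By (0.2), $G_a$ depends on at most $g(G_a)+3\deg G_a-r$ parameters. So $C_y$ depends on at least $g_W-\sum g(G_a)-O(\sigma)$. Using (0.2) again,
$$g_W\ge g(C_y)+\sum g(G_a)\ge g_W-O(\sigma).$$
Since $g(G_a)=O(r)$, this gives (b).

Now $g_W$ is the sum of the genera of the components of $C_0$ and of the first Betti number of its dual graph. Thus this Betti number and the genus of the contracted components are $O(\sigma)$. The components over a multiple curve $A$ have total genus at least $2g(A)-1$, so their genera also sum to $O(\sigma)$. The number of non-contracted components is $O(\sigma)$ by degree. Stability now bounds the number of nodes. $\square$

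By (0.2), it follows from (b) that any union $X$ of components of $C_y$ moves in dimension at least $g(X)-O(\sigma)$ with the other components fixed.

**Proposition 4.3.** *There is $\theta_1>0$, depending only on $S,H,\varepsilon$, with the following property. If $(U,W)$ is admissible and $\dim W\ge\varepsilon n^2/4$, then $W$ contains a large good curve $C$ with $\delta(C)\ge\delta(U)+\theta_1n^2$.*

*Proof.* Fix $r$ so large that $3\deg G_a<r$. Then $G_a$ has a component of positive genus. By lemma 4.1 the components of $C_y$ through the $x_a$ are $\tau$-large, with $\tau$ independent of $\lambda$. For small $\lambda$ they have multiplicity one, by lemma 4.2(c).

Since positive genus is contracted to $x_a$, the sheet of $U$ there has fewer than $\delta(C_y,x_a)$ nodes. By lemma 1.2 and the multiplicity bound, half of these singularities have Milnor number bounded independently of $\lambda$. Apply proposition 3.3(A) to them, with $\lambda$ small. $\square$

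**Lemma 4.4.** *Let $V$ be a principal component with large general curve. There is a constant $\theta>0$ with the following properties.*

*(a) Any $j\le2\theta n^2$ nodes of the general curve are general points of $S$.*

*(b) Mark $s=\lfloor\theta n^2\rfloor$ disjoint pairs of nodes $p_a,q_a$, and take very general points $x_a$. There is an arc of such marked curves along which $p_a,q_a$ tend to $x_a$, and along which the radius $r_a$ of lemma 2.1(i) tends to zero, for every $a$.*

*Proof.* By proposition 1.3(a), $V$ is $\beta$-regular for every $\beta=o(n)$. So it is $m$-regular with $m=\lfloor\theta'n\rfloor$, for a small constant $\theta'>0$. We take $\theta$ much smaller than $\theta'^2$.

Let $N$ be the set of nodes, and let $\Sigma\subset N$ have at most $2\theta n^2$ elements. Suppose $\Gamma\in|mH|$ is integral, passes simply through $\Sigma$ and misses the other nodes. The residual sequence
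$$0\to\mathcal I_N(L-\Gamma)\to(\mathcal I_N\cap\mathcal I_\Sigma^2)(L)\to\mathcal O_\Gamma(L-2\Sigma)\to0$$
shows two things. The nodes in $\Sigma$ move independently. Moreover, the curves of $V$ with those nodes fixed dominate $|\mathcal O_\Gamma(L-2\Sigma)|$.

If all but one of the points of $\Sigma$ are general, a smooth such $\Gamma$ exists. This proves (a) by induction.

For (b), use the curves $\Gamma\in|mH|$ with ordinary cusps of fixed tangent direction at the $x_a$. They can be made to pass through $2s$ general points. So the marked curves of $V$, together with such $\Gamma$, dominate the irreducible space of triples
$$(\Gamma,\Sigma,P),\qquad P\in|\mathcal O_\Gamma(L-2\Sigma)|.$$

Let $\zeta$ be a parameter on $\tilde\Gamma$ at $x_a$. Place $p_a$ at $\zeta_1=\zeta_2=t$ and $q_a$ at $\zeta_3=\zeta_4=t/2$, and put $\zeta_5=-t/6$. Since $\sum1/\zeta_i=0$, the polynomial $\prod(\zeta-\zeta_i)$ has no linear term. It therefore defines a Cartier divisor on $\Gamma$, also for $t=0$. The bundle $L|_\Gamma$ minus all these divisors is globally generated, by degree. Choose a section $P(t)$ of $L|_\Gamma$ equal to a unit times $\prod(\zeta-\zeta_i)$ at each cusp.

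Perturb this arc of triples to high order in $t$, so that it meets the open set just found. After a base change it lifts to curves $F_t=0$ of $V$, and the $\zeta_i$ keep their leading terms.

Factor $F_t$ in the local ring of $S\times\text{disc}$ at $(x_a,0)$. Each factor restricts on $\tilde\Gamma$ to a power of $t$, times a unit, times a subproduct $\prod_{i\in J}(\zeta-\zeta_i)$. Its derivative vanishes at $\zeta=0$, because $\Gamma$ has a cusp. Hence $\sum_{i\in J}1/\zeta_i$ is bounded. This is a local form of the Menelaus–Carnot relation.

No proper nonempty subcollection of $1,1,2,2,-6$ has sum zero. So one irreducible factor carries all five points, and both nodes are singular points of that factor. The normalization of this irreducible surface germ has one point over the origin, and its nearby fibres are connected near that point. Thus $r_a\to0$. $\square$

**Theorem 4.5.** *Let $V$ be a principal component with large general curve. Its monodromy group contains all permutations of a set consisting of all but $o(n^2)$ of the nodes.*

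*Proof.* Call two nodes equivalent if they are equal or their transposition is in the group. If the theorem fails, there are $\lfloor\theta n^2\rfloor$ disjoint pairs $p_a,q_a$ of inequivalent nodes, for some constant $\theta>0$. Let $y$ be the limit of the arc of lemma 4.4(b), in the normalized cover of $V$ which marks them.

Choose $I$ among the points of lemma 4.1, with $|I|\sim\gamma n^2$ and $\gamma$ small. Stratify $|L|$ by the equisingularity type of the support and the multiplicities of the components. By lemma 2.1(i), there is a point $y'\in Z$ near $y$ whose curve lies on a stratum of dimension at least $g-O(|I|)$, where $g$ is the genus of the curves of $V$.

A multiple $\tau$-large component would give $g(C_{y'})\le g-\tau n^2+1$. For small $\gamma$ this contradicts (0.2). So near each $x_a$ the curve $C_{y'}$ is reduced, and it has a singular point where one piece absorbs $p_a$ and $q_a$. By lemma 1.2, half of these points have Milnor number bounded independently of $\gamma$.

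Proposition 3.3(A), with empty base condition, gives a good curve of $V$ with one of these singularities and the same sheet. By propositions 2.2(b) and 2.4, the corresponding $p_a,q_a$ are equivalent, a contradiction. $\square$

## 5. Uniqueness of the Principal Component

**Theorem 5.1.** *Given $S,H$ and $\varepsilon>0$, there is an integer $b$ such that, for $n\gg0$ and $\delta\le(1-\varepsilon)L^2/2$, the variety $V_\delta$ has exactly one $b$-regular component. Its monodromy group is the full symmetric group. The same holds for every larger constant $b$.*

If the theorem fails, there are counterexamples with $b\to\infty$ and $n\ge b^2$. So we may keep the conventions of §2.

Assume $\theta_1\le\varepsilon/50$, and put $u=\lfloor\theta_1n^2\rfloor$ and $\delta^+=\delta+u$. Components with at most $\delta+2u$ nodes then have dimension at least $\varepsilon n^2/3$. Starting from $V_0=|L|$, repeated use of proposition 4.3 and of smoothing gives a principal component of $V_\delta$.

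Let $V$ be any principal component of $V_\delta$. By propositions 4.3 and 2.4 it is a smoothing of a principal component $V^+$ with $\delta^+$ nodes. Theorem 4.5 leaves $o(n^2)$ exceptional nodes on $V^+$. Retaining $\delta$ non-exceptional ones gives a principal component with full symmetric monodromy. So only uniqueness remains.

Smooth the exceptional nodes which $V$ does not retain, and mark those which it retains. We may mark $o(n^2)$ further retained nodes, so that the number $\nu$ of marks is the same for two given components $V$. We obtain a marked component $U_0$ with $\delta^+-o(n^2)$ nodes such that
$$\text{every smoothing of $U_0$ to $\delta$ nodes which retains the marks is $V$.}\tag{5.1}$$

From now on smoothings retain the marks. Call a marked component *related* to $U_0$ if the two have a common smoothing with $\delta^+-o(n^2)$ nodes. We shall show that a component determined by a linear system, independently of $V$, is related to $U_0$.

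**Lemma 5.2.** *Let $U$ be a marked component with large general curve, and $U'$ a smoothing with at least $\delta^+-o(n^2)$ nodes. Then $U$ is related to $U_0$ if and only if $U'$ is.*

*Proof.* One direction is clear. For the other, let $N_1$ be the set of nodes of $U$ retained in the common smoothing with $U_0$, and $N_2$ the set retained in $U'$. By theorem 4.5, a monodromy transformation fixing the marks moves all but $o(n^2)$ elements of $N_1$ into $N_2$. $\square$

Put $w(\mathfrak b)=\nu+\sum\binom{M_c}2$. A *$\mathfrak b$-curve* is a large good curve $C$, with a marking of $V(C)$, such that $C\in V(C)(\mathfrak b)$ and $V(C)$ is related to $U_0$. By proposition 2.4, if $U$ is related to $U_0$, every large good curve of $U(\mathfrak b)$ is a $\mathfrak b$-curve. By lemma 4.4(a), $\mathfrak b$-curves exist when $\mathfrak b$ consists of the $Q_i$ alone.

**Lemma 5.3.** *Let $\mathfrak b$ be small and $C$ a $\mathfrak b$-curve. Let $w(\mathfrak b)\le j\le\delta(C)$ and $j\ge\delta^+-o(n^2)$. Then there is an admissible pair $(U,W)$ such that $U$ is related to $U_0$, $\delta(U)=j+o(n^2)$, and $U=V(C')$ for general $C'\in W$.*

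*Proof.* At each singular point $x$ we choose a number $j_x$ and a locus in $D_x$ with the origin in its closure.

At $P_c$, deform the parametrization to obtain an ordinary $M_c$-fold point at $P_c$ and nodes elsewhere, and smooth some of the nodes. This gives any $\delta$-invariant $j_x$ between $\binom{M_c}2$ and $\delta(C,x)$, on a locus of codimension $j_x+M_c$.

At $Q_i$, take a sheet with $j_x\ge1$ nodes, including the marked one, and require that node to stay at $Q_i$. The codimension is at most $j_x+2$. At any other point take any sheet.

Arrange that $\sum j_x=j$. A component through $C$ of the preimage of the closures of these loci has codimension at most $j+o(n^2)$ in $|L|$. Its general curve $C'$ is good, so $j\le\delta(C')\le j+o(n^2)$. Put $U=V(C')$, and let $W$ be a component of $U(\mathfrak b)$ through $C'$. Since $U$ is a smoothing of $V(C)$, lemma 5.2 applies. $\square$

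Next we create points of high multiplicity. Lemma 4.1 is not enough for this, because its constant $\tau$ deteriorates as $r$ grows. We therefore use spare nodes to join the components of the limit.

**Lemma 5.4.** *Let $(U,W)$ be admissible, with $\dim W\ge\varepsilon n^2/4$ and $U=V(C)$ for general $C\in W$. There are $\tau,\lambda_0>0$, depending only on $S,H,\varepsilon$, such that the following holds for every $r$ and every $\lambda\le\lambda_0$.*

*After smoothing at most $u/4$ nodes and enlarging $W$ accordingly, there is a point $y$ as in lemma 4.2 such that $C_y$ has a $\tau$-large component $X$ of multiplicity one, and half of the $x_a$, $a\in I$, lie on no other component.*

*Proof.* All constants below are independent of $r$ and $\lambda$. For small $\lambda$, lemma 4.2(b) gives $g(C_y)\ge\varepsilon n^2/5$. Hence some component $X$ is $\tau$-large, and it has multiplicity one by lemma 4.2(c). Let $A=\bigcup A_i$ be the reduced union of the other components through the $x_a$. The $A_i$ are nef, since they contain very general points.

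*Step 1. The number $N$ of points of $X\cap A$ is at least $c\,n\deg A-O(\sigma)$, with $c>0$.*

We may assume $N\le g(X)/4$. Move $X$ with $A$ and these $N$ points fixed. This is a family of dimension at least $g(X)-N-O(\sigma)$, in which we may take all common infinitely near points $p$ of $X$ and $A$ to be fixed. Apply (0.2) and Clifford's theorem on their blow-up. We get
$$\sum m_p(X)\le2N+O(\sigma)\le g(X).$$
The genus formula then gives, for a constant $c'>0$,
$$\sum m_p(X)^2\le(1-c')^2X^2,\qquad\sum(m_p(A)-1)^2\le A^2+O(\deg A).$$
By Noether's formula, Cauchy–Schwarz and the index theorem,
$$X\cdot A\le\sum m_p(X)+(1-c')\,X\cdot A+O(n\sqrt{\deg A}).$$
Since $X^2\ge\tau n^2$, the class $X-c''nH$ is big for some constant $c''>0$. So $X\cdot A\ge c''n\deg A$, and the claim follows.

*Step 2.* Let $C_t$ be the arc defining $C_0$. Discard from $X\cap A$ the base points, the $x_a$, the images of the nodes of $C_0$, and the limits of the non-nodal singularities of $C_t$. By lemmas 1.2 and 4.2 these are $O(\sigma)$ points.

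Assign each remaining point to one $A_i$ through it. Each $A_i$ receives at most $n\deg A_i$ points. Select a fraction $\rho$ of those assigned to each $A_i$, where $\rho>0$ is a constant with $2\rho L^2\le u/4$. Let $h$ be the number selected.

Choose one component $Y_i$ of $C_0$ over each $A_i$. At a selected point, a branch of $X$ and a branch of $Y_i$ meet. They deform to the two branches of a node of $C_t$.

Let $U'$ be the smoothing of these $h$ nodes. Let $W'$ be a component of $U'(\mathfrak b)$ containing the germ of $W$ at $C_t$. It is admissible, so $\dim W'\ge g_W+h-o(n^2)$. Normalizing all the other singularities gives, over $W'$ near $C_t$, stable maps of arithmetic genus $g_W+h$.

Impose the points $x_{a,i}(t)$ and let $t\to0$. We obtain an irreducible family $\mathcal Z$ of stable maps to the special fibre, with
$$\dim\mathcal Z\ge g_W+h-r|I|-o(n^2).$$
It contains the map obtained from $C_0$ by gluing the $h$ selected pairs of points.

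Suppose $h'$ of these $h$ nodes persist on the general member of $\mathcal Z$. Removing them does not disconnect the curve, so its components have total genus at most $g_W+h-h'$. As in lemma 4.2, the image cycles depend on at most $g_W+h-h'-r|I|+O(\sigma)$ parameters.

For a given image cycle the stable map depends on $O(\sigma)$ parameters. Indeed, its hidden components specialize to unions of hidden components of $C_0$, and no selected node joins two of these. So they have total genus $O(\sigma)$, and their number and total degree are $O(\sigma)$. The unselected nodes number $O(\sigma)$. The selected ones have finitely many possible positions, because their branches map to distinct curves.

Comparing the two bounds gives $h'=O(\sigma)$.

*Step 3.* Suppose $\deg A>c_2\sigma/n$, for a large constant $c_2$. By step 1, $h\ge\sigma$ and $h\ge2h'$. When a selected node on $Y_i$ is smoothed, $Y_i$ and $X$ become part of one component. That component is again $\tau$-large and of multiplicity one. Since $Y_i$ carries at most $\rho n\deg A_i$ selected nodes, the degree of $X$ increases by at least $h/(2\rho n)$.

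Replace $W$ by $W'$, and $U$ by $V(C')$ for general $C'\in W'$. Replace $y$ by the general point of a component of $\Omega(W',I)$ through the new limit. Multiplicities do not increase, so lemma 4.2 applies with the same constants.

Now repeat. The total number of selected nodes is at most $2\rho n\deg L\le u/4$. As $h\ge\sigma$ at each step, the process stops after boundedly many steps. Then $\deg A=O(\sigma/n)$, so by (0.4) the curve $A$ contains $O(\sigma^2/n^2)=O(\lambda|I|)$ of the points. $\square$

**Proposition 5.5.** *There is $\theta_2>0$, depending only on $S,H,\varepsilon$, with the following property. Suppose $\mathfrak b$ is small, $w(\mathfrak b)<\delta^+$, and a $\mathfrak b$-curve exists. Let $M\ge2$ be a constant, and let $\mathfrak b'$ be obtained by adding $\lfloor\theta_2n^2/M^2\rfloor$ very general points of multiplicity $M$. Then there is a $\tau$-large $\mathfrak b'$-curve, with $\tau$ independent of $M$.*

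*Proof.* Apply lemma 5.3 with $j=\min(\delta(C),\delta^+)$, then proposition 4.3, then lemma 5.3 with $j=\delta^++\lfloor u/2\rfloor$. We obtain an admissible pair, with $U$ related to $U_0$ and having $\delta^++u/2+o(n^2)$ nodes.

Apply lemma 5.4 with $r=(M+2)^2$, and keep the points $x_a$ which lie only on $X$. By lemma 4.2(a), $X$ has multiplicity greater than $M$ at them. By lemma 1.2 and the multiplicity bound,
$$\sum\delta(X,x_a)\le|I|+O(\sqrt r\,\sigma)=O(\lambda n^2).$$
Choose $\lambda$, independently of $M$, so that this is at most $u/8$.

On a general curve of $W$ near $y$, smooth all the singularities near these $x_a$, and keep the other ones $\delta$-constant. We obtain a marked component $U'$ with at least $\delta^+$ nodes, related to $U_0$ by lemma 5.2, and an admissible $W'\supset W$. At the point of $W'$ over $y$, the sheets of $U'$ at the $x_a$ have no nodes.

For small $\lambda$, again independent of $M$, proposition 3.3(B) applies. It gives a $\tau$-large good curve of $W'$ with multiplicity at least $M$ at $|I|/4\ge\theta_2n^2/M^2$ of the points.

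The existence of such a curve is a constructible condition on the points, defined over a fixed countable field. So it holds for every very general configuration. $\square$

*Proof of theorem 5.1.* Let $V_1,V_2$ be principal components of $V_\delta$. Form $U_{0,1},U_{0,2}$ as above, with the same $\nu$.

Proposition 5.5 holds for each constant $M$. By a diagonal argument it holds, for both components at once, for some sequence $M\to\infty$ growing slowly enough. Then $\mathfrak b'$ is again small, and $w(\mathfrak b')\ge w(\mathfrak b)+\theta_2n^2/4$. After boundedly many repetitions we obtain one base condition $\mathfrak b$ with $w(\mathfrak b)\ge\delta^+$, and $\mathfrak b$-curves $C_1,C_2$ for the two components.

Let $\Lambda\subset|L|$ be the linear system of curves with multiplicity at least $M_c$ at each $P_c$ and singular at each $Q_i$. A good curve of $\Lambda$ has canonical sheets.

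- At $P_c$, the locus of multiplicity at least $M_c$ is a linear subspace of $D$, whose general curve has just an ordinary $M_c$-fold point. It lies in a unique sheet with $\binom{M_c}2$ nodes, and we take that sheet.
- At $Q_i$, take the discriminant, with its node marked.
- At the other singular points, take the sheet without nodes.

By proposition 2.4 these sheets determine a marked component $U_\Lambda$ with $w(\mathfrak b)$ nodes. The choice is compatible with passing to nearby curves of $\Lambda$. The good curves form a connected open subset of $\Lambda$, so $U_\Lambda$ does not depend on the curve.

Now $U_\Lambda$ is a smoothing of both $V(C_1)$ and $V(C_2)$. By lemma 5.2 it is related to both $U_{0,1}$ and $U_{0,2}$. Applying that lemma again, $U_{0,1}$ and $U_{0,2}$ have a common smoothing with $\delta^+-o(n^2)\ge\delta$ nodes. By (5.1), $V_1=V_2$. $\square$

Statement (ii) of the introduction is proposition 1.3(b), with $\beta_0=b$.

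**Corollary 5.6.** *There is a constant $c$, depending on $S$ and $H$, such that for $n\gg0$:*

*(a) $V_\delta$ is nonempty, irreducible and regular for $\delta\le L^2/4-cn$;*

*(b) if $S$ has no connected étale double cover, the same holds for $\delta\le L^2/3-cn$. This applies to every smooth surface in $\mathbf P^3$.*

*Proof.* Part (a) follows from theorem 5.1 and proposition 1.3. For (b) we must exclude $k=2$.

The branch curve $B\subset S$ of such a cover is nonempty and has bounded degree. After boundedly many blow-ups of $S$ the branch curve becomes smooth, and we take its double cover as $T$. Since $C$ is nodal, each blow-up lowers the intersection number by a bounded amount. Therefore
$$2(K_T-K)\cdot C\ge C\cdot B-O(1)\ge n-O(1),$$
which contradicts proposition 1.3(b). $\square$
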